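\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sym}{sym}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\newcommand{\res}{\mathfrak{e}}
\numberwithin{equation}{section}

\begin{document}

\title[Hertz's impact law as a limit of viscoelastic solids]{Hertz's impact law and rigid-body collisions as limits of nonlinear viscoelastic solids}
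\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the collision dynamics of rigid bodies from continuum mechanics. We start from three-dimensional, frame-indifferent viscoelastic solids which interact only through non-interpenetration. As their stiffness tends to infinity, every family of weak solutions converges to the same rigid motion, for as long as this motion has only isolated, non-degenerate binary collisions. The coefficient of restitution is determined by a well-posed problem on two half-spaces. If the relaxation time is short compared to the duration of an impact, the contact force obeys Hertz's law and the collision is perfectly elastic. In particular, we obtain the hard-sphere flow. If the two times are comparable, the collision is inelastic, and for proportional damping we identify the impact law explicitly.
\end{abstract}

\maketitle

\section{Introduction}

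We consider colliding viscoelastic solids whose deformation $\eta\colon Q\to\RR^3$ evolves according to
\begin{equation}\label{eq:main}
\rho\,\partial_{tt}\eta+DE(\eta)+D_2R(\eta,\partial_t\eta)=f+\sigma .
\end{equation}
Here $\rho$ is the density, $E$ the elastic energy, $R$ the dissipation potential and $f$ an applied force. The contact force $\sigma$ is the reaction to the constraint that $\eta$ be injective. \v{C}e\v{s}\'ik, Gravina and Kampschulte constructed global weak solutions, first for smooth bodies \cite{CGK22} and then for Lipschitz bodies \cite{CGK23}.

No law of impact enters \eqref{eq:main}. In rigid-body mechanics, on the other hand, the velocities after a collision are undetermined until a coefficient of restitution is prescribed (see \cite{Bal00,Ste00}). The gap between these two descriptions is the starting point of \cite{CGK22}, and it raises a basic question. Do the solutions of \eqref{eq:main} produce an impact law when the bodies are stiff, and if so, which one?

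The expected answer goes back to Hertz \cite{Her82}. He replaced the bodies near the contact point by elastic half-spaces in equilibrium, and found that an indentation $\delta$ is resisted by the force $k\delta^{3/2}$. Rayleigh \cite{Ray06} and Hunter \cite{Hun57} tested the consistency of this picture by computing the vibrations that such a force excites. Viscoelastic half-spaces were studied in \cite{LR60,Hun60,Tin66}. The theory of granular gases uses a damped Hertz law \cite{KK87,BSHP96}, by which the coefficient of restitution at a small impact speed $V$ is about $1-cV^{1/5}$ \cite{SP98}. All of these works take the reduction to a quasistatic contact problem as given.

Among rigorous results, Paoli and Schatzman \cite{PS93} obtain Newton's law of restitution from a stiff spring and dashpot in systems with finitely many degrees of freedom. The small-strain limit of \eqref{eq:main} without contact is treated in \cite{FK18} for quasistatic and in \cite{BKK26} for inertial evolutions. We are not aware of any derivation of Hertz's impact law, or of a coefficient of restitution, from the equations of motion of three-dimensional solids.

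The purpose of this paper is to give such a derivation (Theorem \ref{thm:main}). It applies to every weak solution, allows for large rotations and for anisotropic materials, and identifies the contact pressure during each impact as well as the outcome of the impact.

The main obstacle is that little is known about weak solutions. They need not be unique, as far as the existence theory tells, and they only satisfy an energy inequality. This inequality bounds the rebound speed from above, but it does not exclude that all the energy of the impact is lost. Nor can we test the equation with the velocity (see the discussion of energy estimates in \cite{CGK23}). We test instead with the elastic displacement relative to a co-moving frame. This gives a virial inequality, a tool familiar from singular limits in mechanics \cite{Bor98}, in which the contact force appears weighted by the gap between the undeformed bodies. The inequality concentrates the force at the Hertz scales, yields the complementarity condition in the limit, and shows that no impulse is exchanged on intermediate time scales.

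The paper is organized as follows. Section \ref{sec:results} contains the assumptions and the main results. In Section \ref{sec:impact} we solve the limiting problem on two half-spaces. Section \ref{sec:rigid} splits a weak solution into a rigid motion and an elastic displacement, and Section \ref{sec:geometry} describes the geometry and the forces during a collision. The main theorem is proved in Section \ref{sec:proof}.

\section{Assumptions and main results}\label{sec:results}

\subsection{Viscoelastic solids}
Let $Q=Q_1\cup\dots\cup Q_N$, where the $Q_i\subset\RR^3$ are bounded, connected Lipschitz domains with disjoint closures. The bodies move freely in $\RR^3$. We fix $p>3$, $\rho>0$, $T>0$ and $f\in L^2((0,T)\times Q;\RR^3)$. The admissible deformations are
\[
\E\coloneqq\Big\{\eta\in W^{2,p}(Q;\RR^3):\ \det\nabla\eta>0\text{ on }\overline Q,\ \ \mathcal L^3(\eta(Q))=\int_Q\det\nabla\eta\,dx\Big\}.
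\]
They are of class $C^1$ on $\overline Q$, and open and injective on $Q$ (see \cite{CN87}). For a small parameter $\e>0$ we set
\begin{align*}
E_\e(\eta)&\coloneqq\int_Q\frac1{\e^5}W(\nabla\eta)+\frac{\ell_\e^p}{p\,\e^3}|\nabla^2\eta|^p\,dx,\\
R_\e(\eta,v)&\coloneqq\frac{\gamma_\e}{2\e^3}\int_Q\DD\sym(\nabla\eta^T\nabla v):\sym(\nabla\eta^T\nabla v)\,dx,
\end{align*}
under the following assumptions.
\begin{enumerate}[label=(A.\arabic*),ref=A.\arabic*]
\item\label{A1} $W\in C^1(GL^+(3))$ is of class $C^2$ near the identity $I$. It satisfies $W(AF)=W(F)$ for $A\in SO(3)$, $W(I)=0$, and $W(F)\ge c\dist^2(F,SO(3))$ for some $c>0$.
\item\label{A2} $\DD$ is a symmetric, positive definite linear map on the space of symmetric matrices.
\item\label{A3} The positive numbers $\gamma_\e$ and $\ell_\e$ satisfy, as $\e\to0$,
\[
\gamma_\e\to\gamma\in[0,\infty),\qquad \e/\gamma_\e\to0,\qquad \ell_\e\to0,\qquad \e/\ell_\e^2\to0 .
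\]
\end{enumerate}
By \eqref{A1}, the tensor $\CC\coloneqq D^2W(I)$ acts only on the symmetric part of a matrix and is positive definite on symmetric matrices.

\begin{rmk}[The scaling]
Velocities are of order one and the speed of sound is of order $\e^{-5/2}$. A collision will last for a time of order $\e^2$, with a contact region of diameter of order $\e$. The relaxation time of the material is $\gamma_\e\e^2$, and the condition $\e/\gamma_\e\to0$ says that vibrations are damped within the duration of a collision. Slow collisions with fixed elastic and viscous moduli correspond, after rescaling time, to $\gamma_\e\sim\e^{1/2}$. The conditions on $\ell_\e$ play the same role as their counterparts in \cite{FK18,BKK26}: the second gradient keeps the strain uniformly small, but disappears in the limit.
\end{rmk}

\begin{definition}\label{def:weak}
Let $\eta_0\in\E$ and $\eta^*\in L^2(Q;\RR^3)$. A \emph{weak solution} consists of
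\[
\eta\in L^\infty((0,T);W^{2,p}(Q;\RR^3))\cap W^{1,2}((0,T);W^{1,2}(Q;\RR^3)),
\]
with $\eta(0)=\eta_0$ and $\eta(t)\in\E$ for all $t$, and of an $\RR^3$-valued measure $\sigma$ on $[0,T]\times\partial Q$, such that the following hold.
\begin{enumerate}[label=$(\roman*)$]
\item For all $\varphi\in C([0,T];W^{2,p})\cap C^1_c([0,T);L^2)$,
\begin{multline}\label{eq:weak}
\int_0^T DE_\e(\eta)\langle\varphi\rangle+D_2R_\e(\eta,\partial_t\eta)\langle\varphi\rangle\,dt\\
=\rho\langle\eta^*,\varphi(0)\rangle_{L^2}+\int_0^T\rho\langle\partial_t\eta,\partial_t\varphi\rangle_{L^2}+\langle f,\varphi\rangle_{L^2}\,dt+\int\varphi\cdot d\sigma .
\end{multline}
\item If $(t,x)\in\supp\sigma$, then $\eta(t,x)=\eta(t,x')$ for some $x'\ne x$. Where $\partial Q$ is of class $C^1$, we have $d\sigma=n\,d|\sigma|$, with $n$ the interior unit normal of the deformed body. Moreover, $\int\Phi(t,\eta(t,x))\cdot d\sigma=0$ for every $\Phi\in C_c([0,T]\times\RR^3;\RR^3)$ (action--reaction).
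\item For a.e.\ $t$,
\[
E_\e(\eta(t))+\frac\rho2\|\partial_t\eta(t)\|_{L^2}^2+\int_0^t2R_\e(\eta,\partial_t\eta)\,dt'\le E_\e(\eta_0)+\frac\rho2\|\eta^*\|_{L^2}^2+\int_0^t\langle f,\partial_t\eta\rangle_{L^2}\,dt' .
\]
\end{enumerate}
\end{definition}

Suppose in addition that $W(F)\ge c(\det F)^{-q}-C$ with $q>3p/(p-3)$. Then $(E_\e,R_\e)$ is a standard second-grade pair in the sense of \cite{HK09}, and \cite[Theorem 2.2]{CGK23} provides weak solutions for every $\e$. We never use the way in which they are constructed. By mollification in time, \eqref{eq:weak} extends to all $\varphi\in L^\infty((0,T);W^{2,p})\cap W^{1,2}((0,T);L^2)$ that vanish near $T$.

\subsection{Rigid motions and the impact problem}
Let $c_i$ be the barycenter and $m_i$ the mass of $Q_i$. A rigid configuration $q=(y_i,A_i)_{i}$, with $A_i\in SO(3)$, places the $i$-th body at $B_i\coloneqq r_i(Q_i)$, where $r_i(x)\coloneqq y_i+A_i(x-c_i)$. We write $r$ for the map that equals $r_i$ on $Q_i$, and $\mathcal I_i$ for the inertia tensor of $B_i$ about $y_i$. A state is $X=(y_i,A_i,P_i,L_i)_i$, and free flight is governed by
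\begin{equation}\label{eq:free}
m_i\dot y_i=P_i,\quad \dot A_i=\omega_i\times A_i,\quad \mathcal I_i\omega_i=L_i,\quad \dot P_i=\int_{Q_i}f\,dx,\quad \dot L_i=\int_{Q_i}(r_i-y_i)\times f\,dx .
\end{equation}
The velocity field of the $i$-th body is $v_i(z)\coloneqq\dot y_i+\omega_i\times(z-y_i)$.

\begin{definition}[Regular collision]\label{def:regular}
A collision at time $t_*$ is \emph{regular} if the following hold.
\begin{enumerate}[label=$(\roman*)$]
\item Exactly two of the closed bodies meet, say $\overline B_1$ and $\overline B_2$, and they meet at a single point $z_*$.
\item In Euclidean coordinates $z=(z',z_3)$ centered at $z_*$, they are locally given by $B_1=\{z_3>h_1(z')\}$ and $B_2=\{z_3<-h_2(z')\}$, with $h_i\in C^2$ and $\nabla h_i(0)=0$. The quadratic form
\[
g(\xi)\coloneqq\tfrac12D^2(h_1+h_2)(0)\xi\cdot\xi,\qquad\xi\in\RR^2,
\]
is positive definite.
\item With $\nu\coloneqq e_3$, the impact speed $V\coloneqq-\nu\cdot(v_1-v_2)(t_*-,z_*)$ is positive.
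\end{enumerate}
The \emph{effective mass} $m$ of the collision is defined by
\[
\frac1m\coloneqq\sum_{i=1,2}\Big(\frac1{m_i}+\mathcal I_i^{-1}\big((z_*-y_i)\times\nu\big)\cdot\big((z_*-y_i)\times\nu\big)\Big).
\]
\end{definition}

We attach to a regular collision a problem on the half-spaces $H_1\coloneqq\{\xi_3>0\}$ and $H_2\coloneqq\{\xi_3<0\}$, whose common boundary we identify with $\RR^2$. Let $\HH$ be the space of pairs $U=(U_1,U_2)$ with $U_i\in L^6(H_i;\RR^3)$ and $\nabla U_i\in L^2$, and let $[U]\coloneqq e_3\cdot(U_1-U_2)|_{\RR^2}$. With $A_i=A_i(t_*)$ we set
\[
a(U,\Psi)\coloneqq\sum_{i=1,2}\int_{H_i}\CC\sym(A_i^T\nabla U_iA_i):\sym(A_i^T\nabla\Psi_iA_i)\,d\xi ,
\]
and we define $b(U,\Psi)$ in the same way with $\DD$ in place of $\CC$. The \emph{Hertz constant} is
\[
k\coloneqq\tfrac52\VV(1),\qquad\text{where}\quad\VV(\delta)\coloneqq\min\big\{\tfrac12a(U,U):U\in\HH,\ [U]\ge\delta-g\big\}.
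\]

The unknowns of the \emph{impact problem} depend on a time $s$. They are an indentation $\delta\in W^{2,1}_{\rm loc}$, a displacement $U\in L^\infty_{\rm loc}(\HH)$ with $\gamma\dot U\in L^2_{\rm loc}(\HH)$, and finite measures $\lambda_s\ge0$ on $\RR^2$. For a.e.\ $s$ we require
\begin{gather}
\gamma b(\dot U,\Psi)+a(U,\Psi)=\int[\Psi]\,d\lambda_s\quad\text{for all smooth }\Psi\in\HH\text{ of bounded support},\label{eq:I1}\\
[U]\ge\delta-g,\qquad\supp\lambda_s\subset\{g\le\delta\},\qquad\gamma b(\dot U,U)+a(U,U)=\int(\delta-g)\,d\lambda_s,\label{eq:I2}\\
m\ddot\delta=-\lambda_s(\RR^2).\label{eq:I3}
\end{gather}

\begin{thm}\label{thm:impact}
The impact problem has a solution on $\RR$ with $U=0$ and $\delta=Vs$ for $s\le0$. Any solution on a half-line $[s_0,\infty)$, $s_0<0$, which agrees with it near $s_0$ agrees with it on the whole half-line. There is a number $\res\in(0,1]$ such that $\dot\delta=-\res V$ for all large $s$. Moreover:
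\begin{enumerate}[label=$(\roman*)$]
\item If $\gamma=0$, then $\res=1$ and $\delta$ obeys Hertz's law $m\ddot\delta=-k\delta_+^{3/2}$.
\item If $\gamma>0$, then $\res<1$, and $\res$ depends on $\gamma$, $m$ and $V$ only through $\hat\gamma\coloneqq\gamma(k/m)^{2/5}V^{1/5}$.
\item If $\CC$ is isotropic and $\DD=\CC$, then
\begin{equation}\label{eq:law}
m\ddot\delta=-k\begin{cases}\delta_+^{3/2}+\tfrac32\gamma\,\delta_+^{1/2}\dot\delta&\text{if }\dot\delta\ge0,\\[2pt](\delta+\gamma\dot\delta)_+^{3/2}&\text{if }\dot\delta\le0,\end{cases}
\end{equation}
and $\res=1-c_*\hat\gamma+o(\hat\gamma)$ as $\hat\gamma\to0$. Here $c_*=\frac65(\frac54)^{3/5}\mathrm B(\frac35,\frac32)\approx1.730$, with $\mathrm B$ the Beta function.
\end{enumerate}
\end{thm}

The first line of \eqref{eq:law} is the law of \cite{KK87,BSHP96}, and the expansion of $\res$ is the one found in \cite{SP98}. During the rebound, \eqref{eq:law} agrees with that law only to first order in $\gamma$. This part of the solution is the Kelvin--Voigt case of the construction for receding contact in \cite{Hun60,Tin66}.

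\subsection{Statement of the main result}
We call $X$ a \emph{regular impact motion} on $[0,T]$ if the closed bodies are pairwise disjoint and \eqref{eq:free} holds, except at finitely many times in $(0,T)$. Each of these times must be a regular collision, at which $q$ is continuous and the two colliding bodies receive the impulses
\[
\pm J\nu\ \text{ at }z_*,\qquad J\coloneqq(1+\res)\,mV,
\]
with $\res$ given by Theorem \ref{thm:impact}. That is, $P_1$ and $L_1$ jump by $J\nu$ and $(z_*-y_1)\times J\nu$, and likewise for the second body with $-J$. This is Newton's law with coefficient of restitution $\res$. Such a motion is determined by its initial state.

\begin{thm}\label{thm:main}
Assume \eqref{A1}--\eqref{A3}, and let $X$ be a regular impact motion on $[0,T]$. Let $(\eta_\e,\sigma_\e)$ be any weak solutions whose initial data satisfy
\[
\sup_\e E_\e(\eta_{0,\e})<\infty,\qquad\eta_{0,\e}\to r(0)\ \text{ in }L^2,\qquad\eta_\e^*\rightharpoonup\partial_tr(0)\ \text{ in }L^2 .
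\]
Then the following hold as $\e\to0$.
\begin{enumerate}[label=$(\roman*)$]
\item $\eta_\e\to r$ in $C([0,T];C^1(\overline Q))$, and $\partial_t\eta_\e\to\partial_tr$ in $L^2((0,T);W^{1,2}(Q))$.
\item On $[0,T)\times\partial Q$, the measures $\sigma_\e$ converge weakly$^*$ to the sum, over all collisions, of the point masses $J\nu$ at $(t_*,r_1^{-1}(z_*))$ and $-J\nu$ at $(t_*,r_2^{-1}(z_*))$.
\item For each collision there are $t_\e\to t_*$ and $z_\e\to z_*$ with the following property. For small $\tau>0$, the image of $|\sigma_\e|$, restricted to $[t_*-\tau,t_*+\tau]\times\partial Q_1$, under the map
\[
(t,x)\mapsto\Big(\frac{t-t_\e}{\e^2},\frac{\eta_\e(t,x)-z_\e}{\e}\Big)
\]
converges narrowly to the pressure $\lambda_s\,ds$ of Theorem \ref{thm:impact}.
\end{enumerate}
\end{thm}

For almost all initial positions and velocities, the hard-sphere flow has only binary, non-grazing collisions, occurring one at a time and finitely often in bounded time intervals (see \cite{Ale75} and \cite[Chapter 4]{GST13}). Hence we obtain the following.

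\begin{cor}
Let the $Q_i$ be congruent balls, $f=0$ and $\gamma=0$. For almost all non-overlapping initial positions and initial velocities of the centers, and for every $T$ that is not a collision time, the centers of mass of all weak solutions as in Theorem \ref{thm:main} converge uniformly on $[0,T]$ to the hard-sphere flow.
\end{cor}

The theorem makes no assertion about grazing or simultaneous collisions, collisions at corners, or times beyond an accumulation of impacts.

\section{The impact problem}\label{sec:impact}

By Korn's inequality, $a$ and $b$ are equivalent scalar products on $\HH$. We use $b$. The jump $U\mapsto[U]$ maps $\HH$ onto $\dot H^{1/2}(\RR^2)\subset L^4$, and $\langle\cdot,\cdot\rangle$ denotes the pairing of this space with its dual $\dot H^{-1/2}(\RR^2)$. Recall that a non-negative $\lambda\in\dot H^{-1/2}$ is a Radon measure and a limit of non-negative test functions. It satisfies $\langle\lambda,h\rangle\ge0$ if $h\ge0$, and $\langle\lambda,h\rangle=\int h\,d\lambda$ if $h$ is Lipschitz with compact support.

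Define $\mathsf A\colon\HH\to\HH$ and $\mathsf T\colon\dot H^{-1/2}\to\HH$ by
\[
b(\mathsf AU,\Psi)=a(U,\Psi),\qquad b(\mathsf T\lambda,\Psi)=\langle\lambda,[\Psi]\rangle .
\]
Then $\mathsf A$ is bounded, self-adjoint and positive definite, and \eqref{eq:I1} says that $\lambda_s\in\dot H^{-1/2}$ and $\gamma\dot U+\mathsf AU=\mathsf T\lambda_s$.

The next lemma extends the positivity of Boussinesq's kernel to the viscous case. For the use of the Radon transform in anisotropic contact, compare \cite{Wil66}.

\begin{lem}\label{lem:positive}
Let \eqref{eq:I1} hold on $[s_0,s_1]$, with $U(s_0)=0$ if $\gamma>0$. Then $[U]\ge0$. If also $[U]\ge\delta-g$ on $\{g\le\delta\}$, then $[U]\ge(\delta-g)_+$ and
\begin{equation}\label{eq:lower}
\gamma b(\dot U,U)+a(U,U)\ge\int(\delta-g)_+\,d\lambda_s .
\end{equation}
In particular, \eqref{eq:I2} holds as soon as the left-hand side is at most $\int(\delta-g)\,d\lambda_s$.
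\end{lem}

\begin{proof}
Let $\psi\ge0$ be continuous on the spectrum of $\mathsf A$, and set $\beta(\mu,\mu')\coloneqq b(\psi(\mathsf A)\mathsf T\mu,\mathsf T\mu')$. This is a bounded, symmetric, positive semidefinite form on $\dot H^{-1/2}$. Horizontal translations and the dilations $U\mapsto\kappa^{1/2}U(\kappa\,\cdot)$ preserve $a$ and $b$, and so they commute with $\mathsf A$. Therefore $\beta$ is invariant under translations and under $\mu\mapsto\kappa^{3/2}\mu(\kappa\,\cdot)$. It follows that there is a bounded, even function $h\ge0$ on $S^1$ with
\[
\beta(\mu,\mu')=\int_{\RR^2}\frac{h(\zeta/|\zeta|)}{|\zeta|}\,\hat\mu\,\overline{\hat\mu'}\,d\zeta=\frac12\int_{S^1}h(\theta)\int_\RR\hat\mu(\varrho\theta)\overline{\hat\mu'(\varrho\theta)}\,d\varrho\,d\theta .
\]
For test functions, the inner integral is a positive multiple of the $L^2(\RR)$ product of the Radon transforms of $\mu$ and $\mu'$ in the direction $\theta$. Hence $\beta(\mu,\mu')\ge0$ whenever $\mu,\mu'\ge0$. In other words, $[\psi(\mathsf A)\mathsf T\mu]\ge0$ for $\mu\ge0$.

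Now $U=\mathsf A^{-1}\mathsf T\lambda_s$ if $\gamma=0$, and $U(s)=\gamma^{-1}\int_{s_0}^se^{-(s-s')\mathsf A/\gamma}\mathsf T\lambda_{s'}\,ds'$ if $\gamma>0$. Thus $[U]\ge0$. The other claims follow because the left-hand side of \eqref{eq:lower} equals $\langle\lambda_s,[U]\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:impact}]
\emph{Step 1 (a fixed constraint set):} For $M>0$, choose a smooth $Z\in\HH$ of bounded support with $[Z]=1$ near $\{g\le M\}$, and let
\[
\KK\coloneqq\{Y\in\HH:[Y]\ge-g\text{ on }\{g\le M\}\}.
\]
For $Y\in\KK$ and $G\in\HH$, consider the inequality
\begin{equation}\label{eq:VI}
b(G,\Psi-Y)\ge0\qquad\text{for all }\Psi\in\KK .
\end{equation}
If it holds, then $b(G,\Psi)\ge0$ whenever $[\Psi]\ge0$ on $\{g\le M\}$. So $G=\mathsf T\lambda$ for a measure $\lambda\ge0$ supported in $\{g\le M\}$. Choosing $\Psi$ with $[\Psi]=-g$ near this set gives $\langle\lambda,[Y]\rangle\le-\int g\,d\lambda$. Conversely, \eqref{eq:VI} holds for $G=\mathsf T\lambda$ if $\lambda\ge0$ is supported in $\{g<M\}$ and $\langle\lambda,[Y]\rangle=-\int g\,d\lambda$.

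Together with Lemma \ref{lem:positive}, this proves the following. As long as $\delta<M$, and provided that $U$ vanishes initially if $\gamma>0$, conditions \eqref{eq:I1}--\eqref{eq:I2} are equivalent to $Y\in\KK$ and \eqref{eq:VI} for
\[
Y=U-\delta Z,\qquad G=\gamma\dot U+\mathsf AU .
\]
In that case $\lambda_s(\RR^2)=b(G,Z)$.

\emph{Step 2 ($\gamma=0$):} By Step 1, for each $\delta$ there is exactly one pair $(U^\delta,\lambda^\delta)$ satisfying \eqref{eq:I1}--\eqref{eq:I2}, and $U^\delta$ minimizes $a$ over $\delta Z+\KK$. Since $[U^\delta]\ge\delta-g$ everywhere, it is also the minimizer in the definition of $\VV(\delta)$. Scaling gives $U^\delta(\xi)=\delta U^1(\xi/\sqrt\delta)$ for $\delta>0$, so that $\VV(\delta)=\frac25k\delta_+^{5/2}$ with $k>0$. For all $\delta'$ we have
\[
\VV(\delta')-\VV(\delta)\ge a(U^\delta,U^{\delta'}-U^\delta)\ge(\delta'-\delta)\lambda^\delta(\RR^2).
\]
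Hence $\lambda^\delta(\RR^2)=\VV'(\delta)=k\delta_+^{3/2}$. The problem thus reduces to Hertz's equation, which is uniquely solvable and conserves $\frac m2\dot\delta^2+\VV(\delta)$. This settles the case $\gamma=0$.

\emph{Step 3 ($\gamma>0$):} Let $\pi\coloneqq m\dot\delta+\gamma b(U,Z)$. By Step 1, as long as $\delta<M$, the impact problem is equivalent to
\[
m\dot\delta=\pi-\gamma b(U,Z),\qquad\dot\pi=-a(U,Z),\qquad\dot Y+N_\KK(Y)\ni-\gamma^{-1}\mathsf AU-\dot\delta Z,
\]
where $U=Y+\delta Z$ and $N_\KK$ is the normal cone. After substituting the first equation into the last, this is a bounded linear perturbation of a maximal monotone evolution in $\RR^2\times\HH$. For initial data with $Y\in\KK$, such an evolution has a global, locally Lipschitz solution, which is unique among absolutely continuous ones \cite[Chapter III]{Bre73}. As $M$ is arbitrary, this proves uniqueness.

For existence, define $\delta_{\max}>0$ by $\VV(\delta_{\max})=\frac m2V^2$. Take $M>\delta_{\max}$, and start from $(\delta,\pi,Y)=(0,mV,0)$ at $s=0$. Using $\Psi=Y(s\pm h)$ in \eqref{eq:VI} gives $b(G,\dot Y)=0$ a.e. Therefore $b(G,\dot U)=\dot\delta\,b(G,Z)=-m\dot\delta\ddot\delta$, that is,
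\begin{equation}\label{eq:cellenergy}
\frac m2\dot\delta^2+\frac12a(U,U)+\gamma\int_0^sb(\dot U,\dot U)\,ds'=\frac m2V^2 .
\end{equation}
While $\delta<M$, we have $\VV(\delta)\le\frac12a(U,U)$, and so $\delta\le\delta_{\max}$. Thus $\delta$ never reaches $M$, and we have a global solution.

\emph{Step 4 (rebound):} The function $\delta$ is concave. Suppose that $\dot\delta\ge0$ for all $s$. Then $\int\lambda_s(\RR^2)\,ds\le mV$, and integrating \eqref{eq:I2} gives $\int_0^\infty a(U,U)\,ds\le\delta_{\max}mV$. This contradicts $a(U,U)\ge2\VV(\delta(1))>0$ for $s\ge1$. Hence $\delta$ eventually becomes negative. From then on $\lambda_s=0$, and $\dot\delta$ is a negative constant $-\res V$. By \eqref{eq:cellenergy}, $\res<1$.

For $\kappa,\tau>0$, the functions $\kappa^{-1}\delta(\tau s)$ and $\kappa^{-1}U(\tau s,\sqrt\kappa\,\xi)$ solve the problem with parameters $\gamma/\tau$, $m/(\tau^2\sqrt\kappa)$ and $V\tau/\kappa$. Normalizing the last two proves $(ii)$.

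\emph{Step 5 (the explicit law):} Let $\CC=\DD$ be isotropic, so that $a=b$. Hertz's static solution (see \cite[Chapter 4]{Joh85}) is $\lambda^\delta=c(\delta-\mathsf q)_+^{1/2}d\xi$, with a constant $c>0$ and a positive definite quadratic form $\mathsf q$. It satisfies $[U^\delta]=\delta-g$ on the ellipse $\{\mathsf q\le\delta\}$. The map $\delta\mapsto\lambda^\delta$ is locally Lipschitz into $L^{4/3}\subset\dot H^{-1/2}$, and its derivative is non-negative and supported in the same ellipse.

Let $\delta$ solve \eqref{eq:law} with $\delta=Vs$ for $s\le0$, and let $s_1$ be the time at which $\dot\delta$ vanishes. For $s\le s_1$, the pair
\[
U=U^{\delta},\qquad\lambda_s=\lambda^\delta+\gamma\dot\delta\,\partial_\delta\lambda^\delta
\]
satisfies \eqref{eq:I1}--\eqref{eq:I3}.

For $s\ge s_1$, the function $\bar\delta\coloneqq\delta+\gamma\dot\delta\le\delta$ is non-increasing. Put $\lambda_s\coloneqq\lambda^{\bar\delta(s)}$, and continue $U$ by solving $\gamma\dot U+U=U^{\bar\delta}$. Then \eqref{eq:I1} and \eqref{eq:I3} hold, and the gap $\Gamma\coloneqq[U]-\delta+g$ satisfies
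\[
\gamma\dot\Gamma+\Gamma=[U^{\bar\delta}]-\bar\delta+g\ge0 .
\]
The right-hand side vanishes on the shrinking ellipses $\{\mathsf q\le\bar\delta(s)\}$, and so does $\Gamma(s_1)\ge0$. Hence $\Gamma\ge0$, and $\Gamma(s)=0$ on $\supp\lambda_s$. This is \eqref{eq:I2}, and \eqref{eq:law} follows from uniqueness.

Finally, rescale \eqref{eq:law} to $k=m=V=1$ and $\gamma=\hat\gamma$, and write it as $\ddot\delta=-F_\gamma(\delta,\dot\delta)$. Then
\[
\tfrac12(1-\res^2)=\int\dot\delta\,(F_\gamma-\delta_+^{3/2})\,ds .
\]
As $\gamma\to0$, we have $\gamma^{-1}(F_\gamma-\delta_+^{3/2})\to\frac32\delta_+^{1/2}\dot\delta$ locally uniformly in $(\delta,\dot\delta)$. The solution converges in $C^1_{\rm loc}$ to that of Hertz's equation, for which $\dot\delta^2=1-\frac45\delta_+^{5/2}$. Therefore
\[
\lim_{\gamma\to0}\frac{1-\res}{\gamma}=3\int_0^{(5/4)^{2/5}}x^{1/2}\big(1-\tfrac45x^{5/2}\big)^{1/2}dx=c_* .\qedhere
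\]
\end{proof}

\section{Rigid motion and elastic displacement}\label{sec:rigid}

From now on $(\eta,\sigma)=(\eta_\e,\sigma_\e)$ is as in Theorem \ref{thm:main}, $\e$ is small, and $\ell=\ell_\e$. Constants $C$ do not depend on $\e$, and the symbols $O(\cdot)$ and $o(1)$ are uniform in time. The energy inequality and Gronwall's lemma give
\begin{equation}\label{eq:bounds}
E_\e(\eta(t))+\|\partial_t\eta\|^2_{L^\infty(L^2)}+\int_0^TR_\e(\eta,\partial_t\eta)\,dt\le C .
\end{equation}
This holds for every $t$, since $\eta$ is weakly continuous in $W^{2,p}$.

We separate the rigid part of the motion by means of Eckart's frame \cite{Eck35}. In this section and the next, $y_i$, $A_i$, $r_i$, $B_i$ and $\omega_i$ refer to this $\e$-dependent rigid part.

\begin{lem}\label{lem:split}
There is a curve of rigid configurations $q_\e=(y_i,A_i)_i$, with Lipschitz constant at most $C$, such that the functions $u_i$ defined by
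\[
\eta=r_i+A_iu_i\quad\text{on }Q_i
\]
are orthogonal in $L^2(Q_i)$ to all infinitesimal rigid motions. They have extensions to $\RR^3$ which satisfy
\begin{gather}
\|u_i\|_{W^{1,2}}\le C\e^{5/2},\qquad\|\nabla^2u_i\|_{L^p}\le\frac{C\e^{3/p}}\ell,\qquad\|u_i\|_{L^\infty}+\e\|\nabla u_i\|_{L^\infty}\le\frac{C\e^2}\ell,\label{eq:u}\\
\int_0^T\|\partial_tu_i\|_{W^{1,2}}^2\,dt\le\frac{C\e^3}{\gamma_\e}.\label{eq:udot}
\end{gather}
\end{lem}

\begin{proof}
Let $y_i$ be the mean of $\eta$ over $Q_i$, and let $S\coloneqq\int_{Q_i}\eta\otimes(x-c_i)\,dx$. By the rigidity estimate \cite[Theorem 3.1]{FJM02} and Poincar\'e's inequality, for each $t$ there is a rotation $A'$ with
\[
\|\eta-y_i-A'(x-c_i)\|_{W^{1,2}(Q_i)}\le C\e^{5/2}.
\]
Thus $S=A'S_0+O(\e^{5/2})$, where $S_0\coloneqq\int_{Q_i}(x-c_i)\otimes(x-c_i)\,dx$ is positive definite. Define $A_i\coloneqq S(S^TS)^{-1/2}$. This is a smooth function of $S$, so $|A_i-A'|\le C\e^{5/2}$, and $y_i$ and $A_i$ are uniformly Lipschitz in time by \eqref{eq:bounds}. The function $u_i$ has mean zero, and the symmetry of $A_i^TS$ means that $\int_{Q_i}(x-c_i)\times u_i\,dx=0$.

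We extend $u_i$ by Stein's operator. The first two bounds in \eqref{eq:u} follow from the above and from \eqref{eq:bounds}. They say that $\e^{-2}u_i(\e\,\cdot)$ is bounded in $L^6$ and that its Hessian is $O(1/\ell)$ in $L^p$. The embedding $W^{2,p}\subset C^1$ on unit balls then gives the third bound.

Finally, $\sym(\nabla\eta^T\nabla\partial_t\eta)=\sym((I+\nabla u_i)^T\nabla\partial_tu_i)$, and $\nabla u_i\to0$ uniformly. Since $\partial_tu_i$ is orthogonal to the infinitesimal rigid motions, Korn's inequality and \eqref{eq:bounds} yield \eqref{eq:udot}.
\end{proof}

Note that
\begin{equation}\label{eq:velocity}
\partial_t\eta=\partial_tr_i+\omega_i\times A_iu_i+A_i\partial_tu_i,\qquad\|\partial_tu_i\|_{L^2(Q_i)}\le C,\qquad\int_{Q_i}\partial_tr_i\cdot A_i\partial_tu_i\,dx=0 .
\end{equation}
For a test function of the form $\varphi=A_i\phi$ on $Q_i$, frame indifference turns the contribution of $Q_i$ to the integrand on the left of \eqref{eq:weak} into
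\begin{multline}\label{eq:body}
\int_{Q_i}\frac1{\e^5}DW(I+\nabla u_i):\nabla\phi+\frac{\ell^p}{\e^3}|\nabla^2u_i|^{p-2}\nabla^2u_i:\nabla^2\phi\\
+\frac{\gamma_\e}{\e^3}\DD\sym\big((I+\nabla u_i)^T\nabla\partial_tu_i\big):\sym\big((I+\nabla u_i)^T\nabla\phi\big)\,dx .
\end{multline}
Here $DW(I+\nabla u_i)=\CC\nabla u_i+o(1)|\nabla u_i|$, by \eqref{eq:u}.

\begin{lem}[Balance laws]\label{lem:balance}
Let $P_i\coloneqq\int_{Q_i}\rho\,\partial_t\eta\,dx$ and $L_i\coloneqq\int_{Q_i}\rho(\eta-y_i)\times\partial_t\eta\,dx$. Then $m_i\dot y_i=P_i$ and $\mathcal I_i\omega_i=L_i+O(\e^{5/2})$. As measures in time,
\[
dP_i=\int_{\partial Q_i}d\sigma+\Big(\int_{Q_i}f\,dx\Big)dt,\qquad dL_i=\int_{\partial Q_i}(\eta-y_i)\times d\sigma+\Big(\int_{Q_i}(\eta-y_i)\times f\,dx\Big)dt,
\]
with the initial values given by $\eta_{0,\e}$ and $\eta_\e^*$.
\end{lem}

\begin{proof}
The formula for $\omega_i$ follows from \eqref{eq:velocity} and \eqref{eq:u}. For the last two identities, test \eqref{eq:weak} with $\theta(t)e_j$ and with $\theta(t)e_j\times(\eta-y_i)$ on $Q_i$, and with zero on the other bodies. For these test functions the left-hand side vanishes by frame indifference.
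\end{proof}

We use the right-continuous representatives of $P_i$ and $L_i$, and write $X_\e\coloneqq(y_i,A_i,P_i,L_i)_i$.

\begin{rmk}[Free flight]\label{rmk:free}
By \eqref{eq:u}, the map $\mathrm{id}+u_i$ is injective on $\RR^3$, so no body touches itself. Since also $\|u_i\|_{L^\infty}=o(\e)$, the measure $\sigma$ vanishes on every time interval in which the sets $B_i$ have mutual distances at least $\e$. On such an interval, $X_\e$ solves \eqref{eq:free} up to an error of order $\e^{5/2}$ in $L^1$. By Gronwall's lemma, it stays uniformly close to the solution of \eqref{eq:free} with nearby initial state.
\end{rmk}

\section{Geometry and forces during a collision}\label{sec:geometry}

Fix a regular collision of $X$, with configuration $q_*$, and use the coordinates of Definition \ref{def:regular}. For a rigid configuration $q$ near $q_*$, let $\phi_q$ be the signed distance to $\partial B_2$, negative in $B_2$. It is of class $C^2$ in a fixed neighborhood of $z_*$. For $q=q_*$, its restriction to $\partial B_1$ equals $g(z')+o(|z'|^2)$.

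By the implicit function theorem, the restriction of $\phi_q$ to $\partial B_1$ has a unique minimizer $z_q$ near $z_*$, which is a $C^1$ function of $q$. We set
\[
d(q)\coloneqq\phi_q(z_q),\qquad\nu_q\coloneqq\nabla\phi_q(z_q).
\]
Then $\nu_q$ is the interior unit normal of $B_1$ at $z_q$, and $d(q)_+$ is the distance between $B_1$ and $B_2$. Near $z_*$ we have $\phi_q(z)-d(q)\ge c|z-z_q|^2$ on $\partial B_1$. Along a Lipschitz curve of configurations,
\begin{equation}\label{eq:ddot}
\tfrac d{dt}d(q)=\nu_q\cdot(v_1-v_2)(z_q).
\end{equation}

Throughout this section we assume that there are times $t_\e^-\to t_*$ such that
\begin{equation}\label{eq:setup}
d(q_\e(t_\e^-))=\e,\qquad X_\e(t_\e^-)\to X(t_*-),\qquad\sigma=0\ \text{ for }t\in[t_\e^--\sqrt\e,t_\e^-].
\end{equation}
Let $t_\e^+\coloneqq t_\e^-+\sqrt\e$. For $t$ within $2\sqrt\e$ of $t_\e^-$ we have $q_\e(t)\to q_*$ uniformly. At such times only $\partial Q_1$ and $\partial Q_2$ can touch, and only near $z_*$. We write $z_t$ and $\nu_t$ for $z_q$ and $\nu_q$ at $q=q_\e(t)$, and we define
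\[
\delta_\e(t)\coloneqq-\frac{d(q_\e(t))}{\e^2},\qquad g_\e(t,z)\coloneqq\frac{\phi_{q_\e(t)}(z)-d(q_\e(t))}{\e^2},\qquad w_i(t,z)\coloneqq A_iu_i(t,r_i^{-1}(z)).
\]
In particular, $g_\e\ge c|z-z_t|^2/\e^2$ on $\partial B_1$ near $z_*$.

\begin{lem}\label{lem:geometry}
At these times the following hold.
\begin{enumerate}[label=$(\roman*)$]
\item If $z\in\partial B_1$ and $|z-z_t|\le\e/\ell$, then $\e^{-2}\nu_t\cdot(w_1-w_2)(z)\ge\delta_\e-g_\e(z)-C\e/\ell^2$.
\item $\delta_\e\le C$.
\item Let $(t,x)\in\supp\sigma$ with $x\in\partial Q_1$, and let $z=r_1(x)$. There is a unique $x'\in\partial Q_2$ with $\eta(x')=\eta(x)$. We have $|z-z_t|\le\e/\ell$, $|r_2(x')-z|\le C\e^2/\ell$, $|n(t,x)-\nu_t|\le C\e/\ell$, and
\[
\e^{-2}\,n(t,x)\cdot\big(A_1u_1(x)-A_2u_2(x')\big)=\delta_\e-g_\e(z)+O(\e/\ell^2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $\phi=\phi_{q_\e(t)}$, and let $z=r_1(x)$ with $x\in\partial Q_1$. Since $w_2$ is a contraction, there is a unique $z^\sharp$ with $z^\sharp+w_2(z^\sharp)=z+w_1(z)=\eta(x)$. By \eqref{eq:u},
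\[
|z^\sharp-z|\le C\e^2/\ell,\qquad z^\sharp-z=(w_1-w_2)(z)+O(\e^3/\ell^2).
\]
If $z^\sharp\in B_2$, then $\eta(x)$ lies in the open set $\eta(Q_2)$, which therefore meets $\eta(Q_1)$. This is impossible, so $\phi(z^\sharp)\ge0$. For $|z-z_t|\le\e/\ell$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\phi(z^\sharp)=\e^2\big(g_\e(z)-\delta_\e\big)+\nu_t\cdot(w_1-w_2)(z)+O(\e^3/\ell^2).
\end{equation}
This proves $(i)$.

Next, average $(i)$ over the points of $\partial B_1$ within distance $\e$ of $z_t$. There $g_\e\le C$. By the scaled trace inequality, the average of $|w_i|$ is at most $C\e^{-1/2}(\|w_i\|_{L^6}+\|\nabla w_i\|_{L^2})\le C\e^2$. This proves $(ii)$.

In the situation of $(iii)$ we have $z^\sharp=r_2(x')$, so $\phi(z^\sharp)=0$ and $\phi(z)\le C\e^2/\ell$. By $(ii)$, it follows that $g_\e(z)\le C/\ell$, and hence $|z-z_t|\le C\e\ell^{-1/2}\le\e/\ell$. The normal of $\partial B_1$ is Lipschitz near $z_*$ and $|\nabla u_1|\le C\e/\ell$, which gives the bound on $n-\nu_t$. The last formula now follows from \eqref{eq:taylor}, because $A_1u_1(x)-A_2u_2(x')=z^\sharp-z$.
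\end{proof}

Let $\mu_\e$ be the restriction of $|\sigma|$ to the contact points on $\partial Q_1$ at these times. For continuous $\varphi$ supported in this time interval,
\begin{equation}\label{eq:pairing}
\int\varphi\cdot d\sigma=\int n(t,x)\cdot\big(\varphi(t,x)-\varphi(t,x')\big)\,d\mu_\e(t,x).
\end{equation}
Indeed, $\eta(t)$ is injective on $\overline Q_2$. So Tietze's theorem provides a continuous $\Phi$ with $\Phi(t,\eta)=\varphi$ on $\overline Q_2$, and we can apply the action--reaction principle to it. We denote the impulse exchanged up to time $t$ by
\[
J_\e(t)\coloneqq\mu_\e([t_\e^-,t]\times\partial Q_1).
\]

\begin{lem}\label{lem:impulse}
On $[t_\e^-,t_\e^+]$ we have $J_\e\le C$. Up to $o(1)$, the state $X_\e(t)$ is obtained from $X(t_*-)$ by applying the impulses $\pm J_\e(t)\nu$ at $z_*$. Moreover, for a.e.\ $t$,
\begin{equation}\label{eq:deltadot}
\e^2\dot\delta_\e(t)=V-J_\e(t)/m+o(1).
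\end{equation}
\end{lem}

\begin{proof}
On $\supp\mu_\e$ we have $n\to\nu$ and $\eta\to z_*$ uniformly. Since $P_1$ is bounded, the balance law for $\nu\cdot P_1$ gives $J_\e\le C$. The second claim then follows from Lemma \ref{lem:balance} and \eqref{eq:pairing}. Inserting it into \eqref{eq:ddot} gives \eqref{eq:deltadot}, by the definition of $m$.
\end{proof}

We now come to the central estimate. Set
\[
\mathsf a(t)\coloneqq\frac1{\e^5}\sum_{i=1,2}\int_{Q_i}\CC\sym\nabla u_i:\sym\nabla u_i\,dx,
\]
and define $\mathsf b(t)$ in the same way with $\DD$. By Korn's inequality, both are bounded and comparable to $\e^{-5}\sum_{i=1,2}\|\nabla u_i\|^2_{L^2(Q_i)}$. In integrals with respect to $\mu_\e$, the function $g_\e$ is evaluated at $(t,r_1(t,x))$.

\begin{prop}[Virial inequality]\label{prop:virial}
Uniformly for $t\in[t_\e^-,t_\e^+]$,
\begin{equation}\label{eq:virial}
\frac{1-o(1)}{\e^2}\int_{t_\e^-}^t\mathsf a\,dt'+\frac{\gamma_\e}2\mathsf b(t)+\int_{[t_\e^-,t]\times\partial Q_1}(g_\e-\delta_\e)\,d\mu_\e\le o(1).
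\end{equation}
In particular,
\begin{equation}\label{eq:tight}
\int_{[t_\e^-,t_\e^+]\times\partial Q_1}\big(g_\e+(\delta_\e)_-\big)\,d\mu_\e\le C .
\end{equation}
\end{prop}

\begin{proof}
Let $\theta$ be the following Lipschitz cut-off in time. On $[t_\e^--\sqrt\e,t_\e^-]$, the function $\sqrt\theta$ rises linearly from $0$ to $1$. On $[t_\e^-,t]$ we have $\theta=1$. On $[t,t+h]$, with $h$ small, $\theta$ falls linearly to $0$. We test \eqref{eq:weak} with $\varphi=\e^{-2}\theta A_iu_i$ on $Q_1$ and $Q_2$, and with zero on the other bodies. Put $\alpha\coloneqq\e^{-2}\int\theta\mathsf a\,dt'$.

We begin with the left-hand side, using \eqref{eq:body}. The first term contributes $(1+o(1))\alpha$, and the second is non-negative. The third contributes $-\frac{\gamma_\e}2\int\dot\theta\,\mathsf b\,dt'$, up to an error which by \eqref{eq:u} and \eqref{eq:udot} is at most
\[
\frac{C\e}\ell\,\frac{\gamma_\e}{\e^5}\sum_{i=1,2}\int\theta\|\nabla\partial_tu_i\|_{L^2(Q_i)}\|\nabla u_i\|_{L^2(Q_i)}\,dt'\le\frac{C\e}\ell\sqrt{\gamma_\e\alpha}.
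\]
On the rising part we have $\dot\theta=2\e^{-1/2}\sqrt\theta$, and so
\[
\int_{t_\e^--\sqrt\e}^{t_\e^-}\dot\theta\,\mathsf b\,dt'\le C\e^{-1/2}\,\e^{1/4}\Big(\int\theta\mathsf a\,dt'\Big)^{1/2}=C\e^{3/4}\sqrt\alpha .
\]
Both errors are at most $o(1)(1+\alpha)$. The falling part tends to $\frac{\gamma_\e}2\mathsf b(t)$ as $h\to0$.

We turn to the right-hand side. Here
\[
\partial_t\varphi=\e^{-2}\big(\dot\theta A_iu_i+\theta\,\omega_i\times A_iu_i+\theta A_i\partial_tu_i\big).
\]
Since $\|u_i\|_{L^2}\le C\e^{5/2}$ and $\int|\dot\theta|\,dt'=2$, the first two summands and the force $f$ contribute $O(\e^{1/2})$. By the orthogonality in \eqref{eq:velocity}, the third summand contributes at most
\[
C\e^{1/2}+\frac\rho{\e^2}\sum_{i=1,2}\int_0^T\|\partial_tu_i\|_{L^2(Q_i)}^2\,dt'\le C\e^{1/2}+\frac{C\e}{\gamma_\e}=o(1).
\]
Finally, \eqref{eq:pairing} and Lemma \ref{lem:geometry} $(iii)$ give
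\[
\int\varphi\cdot d\sigma=\int\theta\big(\delta_\e-g_\e+O(\e/\ell^2)\big)\,d\mu_\e .
\]
Letting $h\to0$ and using $J_\e\le C$, we arrive at \eqref{eq:virial}. As $\delta_\e\le C$, this implies \eqref{eq:tight}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We argue by induction over the collisions of $X$. Let $t_0$ be either $0$ or a time between two collisions, and assume that $X_\e(t_0)\to X(t_0)$. For $t_0=0$ this follows from the assumptions on the data. Let $t_*$ be the next collision time. If there is none, Remark \ref{rmk:free} gives convergence on $[t_0,T)$.

\emph{Step 1 (approach):} Let $t_\e^-$ be the first time after $t_0$ at which two of the sets $B_i$ belonging to $q_\e$ have distance $\e$. Continue $X$ beyond $t_*$ as a solution of \eqref{eq:free}. Along this continuation the bodies are disjoint before $t_*$, and $d<0$ just after $t_*$, because $V>0$. By Remark \ref{rmk:free}, it follows that $t_\e^-\to t_*$, that $X_\e-X\to0$ uniformly on $[t_0,\min(t_\e^-,t_*))$, and that \eqref{eq:setup} holds. Hence the results of Section \ref{sec:geometry} apply.

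As long as $\delta_\e\le-\frac12$ on $[t_\e^-,t]$, all terms on the left of \eqref{eq:virial} are non-negative, and so
\begin{equation}\label{eq:quiet}
J_\e(t)+\frac1{\e^2}\int_{t_\e^-}^t\mathsf a\,dt'=o(1).
\end{equation}
By \eqref{eq:deltadot}, there is thus a first time $t_\e'\le t_\e^-+2\e/V$ at which $\delta_\e=-1$. We introduce the rescaled time
\[
s\coloneqq\frac{t-t_\e}{\e^2},\qquad t_\e\coloneqq t_\e'+\frac{\e^2}V ,
\]
in which $t_\e'$ corresponds to $s_0\coloneqq-1/V$. From now on we also regard $\delta_\e$ and $J_\e$ as functions of $s$.

\emph{Step 2 (blow-up):} Let $z_\e\coloneqq z_{t_\e'}$, and choose rotations $O_\e\to I$ with $O_\e\nu_{t_\e'}=e_3$. For $i=1,2$ we set
\[
\hat A_i\coloneqq O_\e A_i(t_\e'),\qquad\xi_i(x)\coloneqq\frac{O_\e(r_i(t_\e',x)-z_\e)}\e,\qquad U_i^\e(s,\xi_i(x))\coloneqq\frac{\hat A_iu_i(t,x)}{\e^2}.
\]
The functions $U_i^\e(s,\cdot)$ are defined on all of $\RR^3$, and $\nabla u_i=\e\hat A_i^T\nabla U_i^\e\hat A_i$. The rotations $\hat A_i$ converge to those of $q_*$. On bounded sets, the domain $\xi_i(Q_i)$ differs from $H_i$ only within a distance $O(\e)$ of $\RR^2$. Lemma \ref{lem:split} becomes
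\begin{equation}\label{eq:U}
\|U_i^\e\|_{L^6}+\|\nabla U_i^\e\|_{L^2}+\ell\|\nabla^2U_i^\e\|_{L^p}+\ell\|U_i^\e\|_{W^{1,\infty}}\le C,\qquad\gamma_\e\int\|\nabla\partial_sU_i^\e\|_{L^2}^2\,ds\le C .
\end{equation}
Let $\lambda^\e$ be the image of $\mu_\e$, restricted to $[t_\e',t_\e^+]$, under $(t,x)\mapsto(s,\xi_1(x))$.

On bounded intervals of $s$, the quantities $q_\e$, $z_t$ and $\nu_t$ change only by $O(\e^2)$. So \eqref{eq:tight} bounds the second moments of $\lambda^\e$ in $\xi$ on such intervals, and these measures are tight there. Moreover, $g_\e=g(\xi')+o(1)$ on $\partial B_1$, locally uniformly in $(s,\xi)$, where $\xi=(\xi',\xi_3)$. By \eqref{eq:deltadot}, the functions $\delta_\e$ are uniformly Lipschitz in $s$.

Along a subsequence we therefore have the following limits on bounded intervals of $[s_0,\infty)$.
\begin{itemize}
\item $\delta_\e\to\delta$ uniformly.
\item $\lambda^\e\to\lambda$ narrowly (if $\lambda$ does not charge the right endpoint), and $\lambda$ is concentrated on $\{\xi_3=0\}$.
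\item $U_i^\e$ converges weakly$^*$ in $L^\infty(\dot H^1(\RR^3))$. The restrictions of the limits to $H_i$ define $U\in L^\infty(\HH)$.
\item If $\gamma>0$, then also $\partial_sU_i^\e$ converges weakly in $L^2(\dot H^1)$, and $U_i^\e(s)$ converges weakly for every $s$.
\end{itemize}
By \eqref{eq:quiet}, both $U$ and $\lambda$ vanish for $s$ near $s_0$. By \eqref{eq:deltadot},
\begin{equation}\label{eq:limitODE}
\delta(s_0)=Vs_0,\qquad\dot\delta(s)=V-\lambda([s_0,s]\times\RR^2)/m\quad\text{for a.e.\ }s .
\end{equation}

\emph{Step 3 (the equation):} Let $\Psi_1,\Psi_2\in C_c^\infty((s_0,\infty)\times\RR^3;\RR^3)$. We test \eqref{eq:weak} with $\varphi=A_i(t)\hat A_i^T\Psi_i(s,\xi_i(x))$ on $Q_i$, $i=1,2$, and use \eqref{eq:body} together with $dt\,dx=\e^5ds\,d\xi$.

By \eqref{eq:U}, the first term of \eqref{eq:body} converges to $\int a(U,\Psi)\,ds$. The second is at most
\[
\ell^p\sum_{i=1,2}\iint|\nabla^2U_i^\e|^{p-1}|\nabla^2\Psi_i|\,d\xi\,ds\le C\ell .
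\]
The third converges to $\gamma\int b(\dot U,\Psi)\,ds$ if $\gamma>0$, and it is $O(\sqrt{\gamma_\e})$ if $\gamma=0$.

On the right-hand side, $\|\partial_t\varphi\|_{L^2(Q)}\le C\e^{-1/2}$ on a time interval of length $O(\e^2)$. So the inertial term vanishes in the limit, and the same is true of the force term. At contact points, Lemma \ref{lem:geometry} $(iii)$ gives $|\xi_2(x')-\xi_1(x)|=O(\e/\ell)$ and $n\to e_3$. Hence \eqref{eq:pairing} converges to $\int[\Psi]\,d\lambda$. Altogether,
\[
\int\gamma b(\dot U,\Psi)+a(U,\Psi)\,ds=\int[\Psi]\,d\lambda .
\]
This identity shows that the time marginal of $\lambda$ is absolutely continuous. Thus $\lambda=\lambda_s\,ds$, and \eqref{eq:I1} holds for a.e.\ $s$. Now \eqref{eq:I3} follows from \eqref{eq:limitODE}.

\emph{Step 4 (the contact conditions):} Let $(s,\xi)$ range over a bounded subset of $[s_0,\infty)\times\RR^2$. There is a point $z\in\partial B_1(t)$ with $z=z_\e+\e O_\e^T\xi+O(\e^2)$. By the Lipschitz bound in \eqref{eq:U},
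\[
\e^{-2}O_\e w_i(t,z)=U_i^\e(s,\xi)+O(\e/\ell).
\]
Lemma \ref{lem:geometry} $(i)$ therefore gives $e_3\cdot(U_1^\e-U_2^\e)(s,\xi)\ge\delta_\e(s)-g(\xi)-o(1)$. Traces on $\RR^2$ are weakly continuous, so $[U]\ge\delta-g$.

Next, we pass to the limit in \eqref{eq:virial} at a rescaled time $S>s_0$. The contribution of $[t_\e^-,t_\e']$ is non-negative and can be dropped. The terms with $\mathsf a$ and $\mathsf b$ are weakly lower semicontinuous, since every compact subset of $H_i$ lies in $\xi_i(Q_i)$ for small $\e$. The term with $g_\e\ge0$ is lower semicontinuous as well, and the term with $\delta_\e$ converges. Since $U$ vanishes near $s_0$, we obtain
\[
\int_{s_0}^S\gamma b(\dot U,U)+a(U,U)\,ds\le\int_{s_0}^S\!\int(\delta-g)\,d\lambda_s\,ds .
\]
By Lemma \ref{lem:positive}, the integrand on the left is at least $\int(\delta-g)_+\,d\lambda_s$ for a.e.\ $s$. So the two integrands agree a.e., and \eqref{eq:I2} holds.

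We have shown that $(\delta,U,\lambda_s)$ solves the impact problem, with $U=0$ and $\delta=Vs$ near $s_0$. By Theorem \ref{thm:impact} it is the solution described there. In particular, the convergences of $\delta_\e$ and $\lambda^\e$ hold without passing to a subsequence.

\emph{Step 5 (separation):} Take $S$ so large that $\delta(S)<0$ and $\dot\delta=-\res V$ on $[S,\infty)$. Then $J_\e(S)\to(1+\res)mV=J$. Since $J_\e$ is non-decreasing, \eqref{eq:deltadot} shows that
\[
\partial_s\delta_\e\le-\res V+o(1)
\]
from the rescaled time $S$ until $t_\e^+$. On this interval we thus have $\delta_\e\le\delta_\e(S)<0$. By \eqref{eq:tight}, the impulse exchanged in it is at most $C/|\delta_\e(S)|$. Letting first $\e\to0$ and then $S\to\infty$, we find that the total impulse on $[t_\e^-,t_\e^+]$ converges to $J$. By Lemma \ref{lem:impulse},
\[
X_\e(t_\e^+)\to X(t_*+).
\]
The bound on $\partial_s\delta_\e$ also gives $d(q_\e(t_\e^+))\ge\frac12\res V\sqrt\e>\e$.

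After $t_\e^+$, Remark \ref{rmk:free} applies for as long as the distances remain at least $\e$. Along $X$, the derivative \eqref{eq:ddot} is at least $\frac12\res V$ on some interval $(t_*,t_*+2\tau)$, and all other pairs of bodies stay apart there. So $d(q_\e)$ keeps increasing, there is no contact in $[t_\e^+,t_*+\tau]$, and $X_\e(t_*+\tau)\to X(t_*+\tau)$. This closes the induction.

\emph{Step 6 (conclusion):} We have proved that $X_\e(t)\to X(t)$ for every $t<T$ other than the collision times. Since the curves $q_\e$ are uniformly Lipschitz, $q_\e\to q$ uniformly, and $\dot q_\e\to\dot q$ in $L^2$. Together with \eqref{eq:u}, \eqref{eq:udot} and \eqref{eq:velocity}, this proves $(i)$.

The measure $\sigma_\e$ is carried by the intervals $[t_\e^-,t_\e^+]$. Thus $(ii)$ follows from \eqref{eq:pairing}, Lemma \ref{lem:geometry} $(iii)$ and the convergence of the total impulse.

Finally, $\e^{-1}(\eta(t,x)-z_\e)=O_\e^T\xi_1(x)+o(1)$ on bounded intervals of $s$. The image measures in $(iii)$ therefore converge vaguely to $\lambda_s\,ds$, by Steps 2--4 and \eqref{eq:quiet}. Their total masses converge to $J$, which is the mass of $\lambda_s\,ds$. Hence they converge narrowly.
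\end{proof}

\begin{thebibliography}{BSHP96}

\bibitem[Ale75]{Ale75} R.~K. Alexander. \emph{The infinite hard-sphere system}. PhD thesis, University of California, Berkeley, 1975.

\bibitem[Bal00]{Bal00} P.~Ballard. The dynamics of discrete mechanical systems with perfect unilateral constraints. \emph{Arch. Ration. Mech. Anal.}, 154:199--274, 2000.

\bibitem[BKK26]{BKK26} B.~Bene\v{s}ov\'a, M.~Kampschulte, and M.~Kru\v{z}\'ik. On the passage from nonlinear to linearized viscoelastodynamics. arXiv:2603.02988, 2026.

\bibitem[Bor98]{Bor98} F.~Bornemann. \emph{Homogenization in Time of Singularly Perturbed Mechanical Systems}. Lecture Notes in Mathematics 1687. Springer, 1998.

\bibitem[Br\'e73]{Bre73} H.~Br\'ezis. \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.

\bibitem[BSHP96]{BSHP96} N.~V. Brilliantov, F.~Spahn, J.-M. Hertzsch, and T.~P\"oschel. Model for collisions in granular gases. \emph{Phys. Rev. E}, 53:5382--5392, 1996.

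\bibitem[\v{C}GK22]{CGK22} A.~\v{C}e\v{s}\'ik, G.~Gravina, and M.~Kampschulte. Inertial evolution of non-linear viscoelastic solids in the face of (self-)collision. arXiv:2212.00705, 2022.

\bibitem[\v{C}GK23]{CGK23} A.~\v{C}e\v{s}\'ik, G.~Gravina, and M.~Kampschulte. Inertial (self-)collisions of viscoelastic solids with Lipschitz boundaries. arXiv:2312.00431, 2023.

\bibitem[CN87]{CN87} P.~G. Ciarlet and J.~Ne\v{c}as. Injectivity and self-contact in nonlinear elasticity. \emph{Arch. Ration. Mech. Anal.}, 97:171--188, 1987.

\bibitem[Eck35]{Eck35} C.~Eckart. Some studies concerning rotating axes and polyatomic molecules. \emph{Phys. Rev.}, 47:552--558, 1935.

\bibitem[FJM02]{FJM02} G.~Friesecke, R.~D. James, and S.~M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.}, 55:1461--1506, 2002.

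\bibitem[FK18]{FK18} M.~Friedrich and M.~Kru\v{z}\'ik. On the passage from nonlinear to linearized viscoelasticity. \emph{SIAM J. Math. Anal.}, 50:4426--4456, 2018.

\bibitem[GST13]{GST13} I.~Gallagher, L.~Saint-Raymond, and B.~Texier. \emph{From Newton to Boltzmann: Hard Spheres and Short-Range Potentials}. European Mathematical Society, 2013.

\bibitem[Her82]{Her82} H.~Hertz. \"Uber die Ber\"uhrung fester elastischer K\"orper. \emph{J. Reine Angew. Math.}, 92:156--171, 1882.

\bibitem[HK09]{HK09} T.~J. Healey and S.~Kr\"omer. Injective weak solutions in second-gradient nonlinear elasticity. \emph{ESAIM Control Optim. Calc. Var.}, 15:863--871, 2009.

\bibitem[Hun57]{Hun57} S.~C. Hunter. Energy absorbed by elastic waves during impact. \emph{J. Mech. Phys. Solids}, 5:162--171, 1957.

\bibitem[Hun60]{Hun60} S.~C. Hunter. The Hertz problem for a rigid spherical indenter and a viscoelastic half-space. \emph{J. Mech. Phys. Solids}, 8:219--234, 1960.

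\bibitem[Joh85]{Joh85} K.~L. Johnson. \emph{Contact Mechanics}. Cambridge University Press, 1985.

\bibitem[KK87]{KK87} G.~Kuwabara and K.~Kono. Restitution coefficient in a collision between two spheres. \emph{Jpn. J. Appl. Phys.}, 26:1230--1233, 1987.

\bibitem[LR60]{LR60} E.~H. Lee and J.~R.~M. Radok. The contact problem for viscoelastic bodies. \emph{J. Appl. Mech.}, 27:438--444, 1960.

\bibitem[PS93]{PS93} L.~Paoli and M.~Schatzman. Mouvement \`a un nombre fini de degr\'es de libert\'e avec contraintes unilat\'erales: cas avec perte d'\'energie. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.}, 27:673--717, 1993.

\bibitem[Ray06]{Ray06} Lord Rayleigh. On the production of vibrations by forces of relatively long duration, with application to the theory of collisions. \emph{Philos. Mag.}, 11:283--291, 1906.

\bibitem[SP98]{SP98} T.~Schwager and T.~P\"oschel. Coefficient of normal restitution of viscous particles and cooling rate of granular gases. \emph{Phys. Rev. E}, 57:650--654, 1998.

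\bibitem[Ste00]{Ste00} D.~E. Stewart. Rigid-body dynamics with friction and impact. \emph{SIAM Rev.}, 42:3--39, 2000.

\bibitem[Tin66]{Tin66} T.~C.~T. Ting. The contact stresses between a rigid indenter and a viscoelastic half-space. \emph{J. Appl. Mech.}, 33:845--854, 1966.

\bibitem[Wil66]{Wil66} J.~R. Willis. Hertzian contact of anisotropic bodies. \emph{J. Mech. Phys. Solids}, 14:163--176, 1966.

\end{thebibliography}

\end{document}
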